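\documentclass[]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dd}{\partial\bar{\partial}}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ho}{\hat{\omega}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Schauder estimates and Ricci curvature]{Schauder and Calder\'on--Zygmund estimates under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation \(\Delta u=f\) on K\"ahler manifolds, with constants that depend only on lower bounds for the Ricci curvature and the volume. We prove the Calder\'on--Zygmund estimate for \(\dd u\) in every dimension and for every finite exponent \(p\geq2\). In complex dimension two we prove the Schauder estimate, which bounds \(\dd u\) pointwise by a H\"older or Dini norm of \(f\). We show that this second estimate is false in every higher dimension. The positive results apply to metrics with cone singularities along arbitrary klt divisors. Their proofs use a monotonicity formula for one-forms modulo exact forms, and need no local model for the metric.
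\end{abstract}

\maketitle

\section{Introduction}

Let \(\C_\beta\) be the flat cone of angle \(2\pi\beta<2\pi\). Donaldson \cite{Don} showed that a solution of \(\Delta u=f\) on \(\C_\beta\times\C^{n-1}\), with \(f\) H\"older continuous, has H\"older continuous complex Hessian, although its real Hessian can be unbounded. This is the linear estimate behind the continuity method for K\"ahler--Einstein metrics with cone singularities along a smooth divisor. Guo--Song \cite{GS} and de Borbon--Edwards \cite{dBE} extended it to products of two dimensional cones, which are the models at a normal crossing. The latter authors put forward the extension to more general conical singularities as the next goal.

Beyond normal crossings there is usually no explicit model to work with. What the metrics still have in common is that they are limits of smooth metrics with lower bounds on the Ricci curvature and on the volume. In this paper we determine which of the two classical second order estimates follow from these bounds alone. The answer depends on the dimension.

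\subsection{Main results}
Let \((M,g)\) be a complete K\"ahler manifold of complex dimension \(n\geq2\), let \(o\in M\), and assume that
\begin{equation}\label{hyp}
\Ric\geq-g,\qquad \vol B(o,1)\geq v>0 .
\end{equation}
In the first two theorems \(u\) is a smooth function on \(B(o,2)\) and \(f=\Delta u\).

\begin{theorem}\label{thmCZ}
For every \(2\leq p<\infty\) there is \(C=C(n,v,p)\) such that
\[
\|\dd u\|_{L^p(B(o,1))}\leq C\left(\|f\|_{L^p(B(o,2))}+\|u\|_{L^2(B(o,2))}\right).
\]
\end{theorem}

\begin{theorem}\label{thmSch}
Let \(n=2\). There is \(C=C(v)\) such that, for every \(x\in B(o,1)\),
\[
|\dd u|(x)\leq C\left(|f(x)|+\int_0^1\sup_{B(x,r)}|f-f(x)|\,\frac{dr}{r}+\|u\|_{L^2(B(o,2))}\right).
\]
\end{theorem}

\begin{theorem}\label{thmEx}
Let \(n\geq3\). There are \(v>0\), closed K\"ahler manifolds \((M_k,g_k,o_k)\) of dimension \(n\) satisfying \eqref{hyp}, and harmonic functions \(u_k\) on \(B(o_k,1)\), such that \(|u_k|\leq1\) and \(|\dd u_k|(o_k)\to\infty\).
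\end{theorem}

Three simple examples explain the form of Theorems \ref{thmCZ} and \ref{thmSch}. In the first two, the tip of the cone can be rounded off keeping the curvature non-negative and the function harmonic.

\begin{enumerate}
\item The real Hessian cannot be estimated. On \(\C_\beta\), the Hessian of \(\mathrm{Re}\,z\) has size \(r^{1/\beta-2}\). For any \(p>2\) this is not in \(L^p\) once \(\beta\) is close to \(1\).
\item There is no uniform modulus of continuity for \(\dd u\). On \(\C_\beta\times\C\), the complex Hessian of the harmonic function \(\mathrm{Re}(z_1\bar z_2)\) has size \(r^{1/\beta-1}\), and the exponent tends to zero as \(\beta\to1\). The pointwise bound is the part of the Schauder estimate that can hold under \eqref{hyp}.
\item The volume bound is needed. On the Taub--NUT space, the moment map of the triholomorphic circle action is harmonic, grows linearly, and is not pluriharmonic.
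\end{enumerate}

\subsection{Sketch of the proofs}
If \(u\) is harmonic, then \(\eta=dd^cu\) is exact and coclosed. We retain only this, and study one-forms \(\alpha\) with \(d^*d\alpha=0\) on a Riemannian manifold. On a ball of radius \(r\) we measure \(\alpha\), modulo exact forms, by a weighted square norm \(A(r)\) which scales like \(|d\alpha|^2\). On a cone with non-negative Ricci curvature, \(A\) is non-decreasing. In general there is an error of relative size \(\delta(r)\), where \(\delta^2\) is the rate of change of the volume ratio. Since \(\int\delta^2\,dr/r\) is bounded, \(A(r)\) grows more slowly than any power of \(1/r\). Together with a small amount of regularity for the components of \(\eta\), this gives Theorem \ref{thmCZ}.

A pointwise bound needs errors of size \(\delta^2\). When \(n=2\) the form \(\eta\) is anti-self-dual. Its energy \(E(r)\) then satisfies an exact identity, and the terms of first order in \(\delta\) cancel in the derivative of \(2A-E\). The price is a new term of the wrong sign, which we absorb in Proposition \ref{keystep}.

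When \(n\geq3\) the first order errors can add up. The metrics in Theorem \ref{thmEx} are toric. At most scales they resemble a product of three two dimensional cones, whose angles run many times around a small loop as the scale decreases. A loop of size \(\epsilon\) changes the volume ratio by \(O(\epsilon^2)\), and multiplies a suitable quadratic harmonic function by about \(1+3\epsilon\).

\subsection{Cone metrics along arbitrary divisors}
Let \((M,\ho)\) be a compact K\"ahler manifold. Let \(\psi\) be a quasi-plurisubharmonic function with \(e^{-\psi}\in L^q\) for some \(q>1\). We write \(\omega_\psi\) for the positive current in \([\ho]\), with bounded potential, whose Monge--Amp\`ere measure is a constant multiple of \(e^{-\psi}\ho^n\); see \cite{Ko}. Cone metrics along a klt divisor \(D=\sum_a(1-\beta_a)D_a\), with \(0<\beta_a<1\), correspond to
\begin{equation}\label{divpsi}
\psi=\sum_a(1-\beta_a)\log|s_a|^2+\text{a smooth function},
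\end{equation}
where \(s_a\) is a defining section of \(D_a\). We make no other assumption on the singularities of \(D\). In this case \(\omega_\psi\) is a smooth K\"ahler metric on \(M\setminus D\), and we use it to define the Laplacian and the norms of tensors.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let \(\psi\) be as in \eqref{divpsi} and let \(2\leq p<\infty\). For every \(f\in L^p(\omega_\psi^n)\) with zero mean, there is a finite energy solution of \(\Delta u=f\) on \(M\setminus D\) with \(\|\dd u\|_{L^p}\leq C\|f\|_{L^p}\).
\item If moreover \(n=2\) and \(f\in C^\gamma(M,\ho)\) with \(0<\gamma<1\), then \(\sup|\dd u|\leq C\|f\|_{C^\gamma}\).
\item Let \(n=2\), and let \(\psi\) be any quasi-plurisubharmonic function with \(e^{-\psi}\in L^q\). For every smooth function \(F\) there is \(C\) such that \(C^{-1}\omega_\psi\leq\omega_{\psi+F}\leq C\omega_\psi\).
\end{enumerate}
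\end{corollary}

The examples of Theorem \ref{thmEx} are not Einstein, and their weights \(\psi\) vary with \(k\). They do not decide whether item (2) holds for a fixed divisor when \(n\geq3\), and we do not address that question here.

\subsection{Comparison with other works}
The estimates in \cite{Don,GS,dBE}, and the \(L^p\) estimates of Chen--Wang \cite{CW} for a smooth divisor, are proved on explicit flat models. Other models are treated by de Borbon--Spotti \cite{dBS}, for line arrangements, and by Klemmensen \cite{Kl}, for Calabi--Yau cones with smooth link. On a given model these methods yield H\"older estimates for \(\dd u\), with exponents and constants that depend on the model. For normal crossing divisors, item (3) of Corollary \ref{cor} follows in all dimensions from Guenancia--P\u aun \cite{GP}. Near singularities of K\"ahler--Einstein limit spaces, Chiu--Sz\'ekelyhidi \cite{CS} obtain estimates at the level of potentials. The recent Schauder estimate of Li--Wang--Zheng \cite{LWZ} for the Monge--Amp\`ere equation concerns a fixed smooth background metric.

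Calder\'on--Zygmund inequalities for the real Hessian on complete manifolds were studied by G\"uneysu--Pigola \cite{GuP}. A lower Ricci bound suffices for \(1<p\leq2\), see \cite{CCT}. De Philippis--N\'u\~nez-Zimbr\'on \cite{DN} showed that for large \(p\) even a lower sectional curvature bound does not suffice. Theorem \ref{thmCZ} shows that on non-collapsed K\"ahler manifolds the failure is confined to the \((2,0)\) part of the Hessian.

The idea of controlling \(\dd u\) through the one-form \(d^cu\) comes from the study of harmonic one-forms on Ricci-flat cones by Cheeger--Tian \cite{CT} and Hein--Sun \cite{HS}. It also underlies Chiu's Liouville theorem \cite{Chiu} on Calabi--Yau manifolds with maximal volume growth, which is the closest precedent for Section \ref{secmon}. In a related direction, Jian--Song \cite{JS} use the Hodge heat equation together with entropy bounds along the K\"ahler--Ricci flow. Our integrations by parts are weighted versions of Yano's formulas \cite{Yano}. To pass from harmonic functions to Poisson's equation we follow Caffarelli--Peral \cite{CP}, Acerbi--Mingione \cite{AM} and Wang \cite{Wang}. The mechanism in Theorem \ref{thmEx} is related to the failure of contraction for gradient flows in non-Euclidean normed spaces, found by Ohta--Sturm \cite{OS}.

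\subsection*{Organization}
Section \ref{secL2} introduces the quantities \(\delta\) and \(A\). Section \ref{secmon} contains the monotonicity formula, Proposition \ref{identities}. Theorems \ref{thmCZ}, \ref{thmSch} and \ref{thmEx} are proved in Sections \ref{secCZ}, \ref{secSch} and \ref{secEx}, and Corollary \ref{cor} in Section \ref{seccone}. Appendix \ref{app} constructs the piecewise linear flow used for Theorem \ref{thmEx}.

\section{\(L^2\)-theory}\label{secL2}

\subsection{Preliminaries and notation}
Until the end of Section \ref{secLp}, \((M,g)\) is any complete Riemannian manifold of dimension \(m\geq3\) that satisfies \eqref{hyp}. Multiplying \(g\) by a constant that depends on \(m\) and \(v\), and using a covering argument, we can assume that \(M\) has diameter at least \(100\). All our balls have center in \(B(o,10)\) and radius at most \(20\). Constants \(C,c>0\) depend only on \(m\), \(v\) and the exponents in the statement at hand. We write \(B_r=B(x,r)\) when the center is clear, identify one-forms with vector fields, and set
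\[
\|T\|_{p;x,r}=\left(r^{-m}\int_{B(x,r)}|T|^p\right)^{1/p}.
\]

We use the following standard consequences of \eqref{hyp}, together with their scaled versions; see \cite{Li,SC,CC96}.
\begin{itemize}
\item The volume of \(B_r\) is comparable to \(r^m\). The Sobolev and Sobolev--Poincar\'e inequalities hold on balls. Hence so do Moser's estimates, and so does the dual estimate of Stampacchia,
\begin{equation}\label{stamp}
\|w\|_{W^{1,1+1/m}(B_1)}\leq C|\Delta w|(B_1)\qquad\text{for }w\in W^{1,2}_0(B_1).
\end{equation}
\item For \(2\leq p\leq\infty\) we have
\begin{equation}\label{grad}
\|w\|_{W^{1,p}(B_1)}\leq C\left(\|\Delta w\|_{L^p(B_2)}+\|w\|_{L^1(B_2)}\right).
\end{equation}
For \(p=2\), the right hand side also bounds \(\|\nabla^2w\|_{L^2(B_1)}\).
\item There are cut-off functions with bounded gradient and bounded Laplacian.
\item For \(t\leq1\), the heat semigroup \(P_t\) has Gaussian upper bounds and satisfies \(\|\nabla P_tw\|_{L^\infty}\leq Ct^{-1/2}\|w\|_{L^\infty}\).
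\end{itemize}

\subsection{Geodesic balls}
Fix a point \(x\). Let \(\rho=d(x,\cdot)\) and \(Y=\rho\nabla\rho\). The measure
\[
\mu=m\,dV-\Delta(\rho^2/2)
\]
vanishes on a cone with vertex \(x\). We define
\[
\delta(r)^2=r^2+r^{-m}|\mu|(B_r).
\]
Note that \(\delta(s)\leq(r/s)^{m/2}\delta(r)\) for \(s\leq r\).

\begin{lemma}\label{deltalem}
We have \(\int_0^{20}\delta(r)^2\,dr/r\leq C\).
\end{lemma}

\begin{proof}
By Laplacian comparison, \(|\mu|\leq\mu+C\rho^2dV\). Let \(V(r)=\vol B_r\). For almost every \(r\) we have \(\mu(B_r)=mV-rV'\), that is, \(r^{-m-1}\mu(B_r)=-(r^{-m}V)'\). Now integrate.
\end{proof}

In particular \(\delta\) is bounded on \((0,10]\), and \(\sum_{k\geq0}\delta(2^{-k}r)^2\leq C\) for \(r\leq10\).

To \emph{rescale to \(r=1\)} means to multiply the metric, and any one-form under consideration, by \(r^{-2}\). We continue to compute \(\delta\) in the original metric, so the Ricci curvature of the rescaled metric is at least \(-\delta(r)^2\).

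\begin{lemma}\label{blem}
Let \(\delta=\delta(4r)\) and rescale to \(r=1\). There is a smooth function \(b\) on \(B_4\) such that \(X=\nabla b\) and \(S=\nabla^2b-g\) satisfy \(|X|\leq C\) on \(B_3\) and
\[
\|b-\rho^2/2\|_{L^1(B_3)}+\|X-Y\|_{L^{2+2/m}(B_3)}+\|S\|_{L^2(B_2)}\leq C\delta .
\]
\end{lemma}

\begin{proof}
As in \cite{CC96}, solve \(\Delta b=m\) with \(b-\rho^2/2\in W^{1,2}_0(B_4)\). By \eqref{stamp}, the \(W^{1,1+1/m}\) norm of \(b-\rho^2/2\) is at most \(C\delta^2\). By \eqref{grad}, \(X\) is bounded on \(B_3\). These two facts give the first two estimates. They also show that \(|X|^2-2b\) has norm at most \(C\delta^2\) in \(L^1(B_3)\). Bochner's formula reads
\[
\Delta(|X|^2-2b)=2|S|^2+2\Ric(X,X),
\]
and we integrate it against a cut-off function.
\end{proof}

\subsection{Scaled \(L^2\)-norms modulo exact forms}
We call a smooth one-form \(\alpha\) \emph{stationary} if \(d^*d\alpha=0\), and we write \(\eta=d\alpha\). If \(M\) is K\"ahler and \(u\) is harmonic, then \(dd^cu\) is a closed primitive \((1,1)\)-form. Such a form is coclosed, so \(d^cu\) is stationary.

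For any one-form \(\alpha\), set
\[
a(x,r)=r^{-1}\inf_h\|\alpha-dh\|_{2;x,r}.
\]
We also need a weighted version. Let \(\phi_r=1-\rho^2/r^2\) and
\[
(\alpha,\xi)_r=r^{-m-2}\int_{B_r}\langle\alpha,\xi\rangle\,\phi_r^4 .
\]
The forms \(dh\), with \(h\in W^{1,2}_{\mathrm{loc}}(B_r)\) and \((dh,dh)_r<\infty\), make up a closed subspace for this inner product. Let \(\alpha_r\) be the projection of \(\alpha\) to its orthogonal complement, and put
\[
A(r)=(\alpha_r,\alpha_r)_r .
\]
Then \(r^{m+2}A(r)\) is non-decreasing, and \(A(r)\leq a(x,r)^2\leq CA(2r)\). When \(r=1\) we write \(\phi=\phi_1\). Orthogonality gives
\begin{equation}\label{gauge}
\dv(\phi^4\alpha_1)=0,\qquad\text{that is,}\qquad\dv\alpha_1=8\phi^{-1}\langle Y,\alpha_1\rangle .
\end{equation}

\begin{lemma}\label{gaugelem}
Let \(\alpha\) be stationary on \(B_{2r}\), and rescale to \(r=1\). Then
\[
\sup_{B_1}\phi^2|\alpha_1|^2+\int_{B_1}\phi^4|\nabla\alpha_1|^2+\int_{B_1}|\eta|^2\leq CA(2).
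\]
\end{lemma}

\begin{proof}
Assume \(A(2)\leq1\). Let \(\alpha_0\) minimize the \(L^2(B_{3/2})\) norm among the forms \(\alpha-dh\). It is coclosed and stationary, hence harmonic, and so \(\Delta|\alpha_0|^2\geq2|\nabla\alpha_0|^2-C|\alpha_0|^2\). It follows that \(|\alpha_0|\leq C\) on \(B_1\) and \(\int_{B_1}|\nabla\alpha_0|^2\leq C\). This bounds \(\eta\).

Write \(\alpha_1=\alpha_0-dh\). Then \(\int|dh|^2\phi^4\leq C\), and by \eqref{gauge}
\begin{equation}\label{heq}
|\Delta h|\leq C\phi^{-1}(1+|dh|).
\end{equation}
We claim that \(|h|\leq C\), after subtracting a constant. By Laplacian comparison there is a uniform \(r_0<1\) such that \(\dv(\phi^4\nabla\rho)\leq-\phi^3\) on \(\{r_0<\rho<1\}\). By the Poincar\'e inequality and Moser's estimate, we can assume that \(|h|<C_1\) on \(\overline B_{r_0}\). Let \(\zeta=\min\{1,(h-C_1-C_2\rho)_+\}\). Since \(\alpha_1\) is orthogonal to \(d\zeta\),
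\[
\int|d\zeta|^2\phi^4=\int\langle\alpha_0-C_2\,d\rho,d\zeta\rangle\phi^4=\int\zeta\,\dv\left(C_2\phi^4\nabla\rho-\phi^4\alpha_0\right).
\]
We have \(|\dv(\phi^4\alpha_0)|\leq C\phi^3\), so the right hand side is non-positive for large \(C_2\). Hence \(\zeta=0\). The same argument applies to \(-h\), and the claim follows.

Now apply \eqref{grad} and \eqref{heq} on the balls \(B(y,c\phi(y))\), absorbing the first order term in the usual way. On each of them we get \(|dh|\leq C\phi^{-1}\), and the mean of \(|\nabla^2h|^2\) is at most \(C\phi^{-4}\). Summing over a Whitney covering of \(B_1\) finishes the proof.
\end{proof}

These bounds show that no boundary terms arise at \(\{\phi=0\}\) in the integrations by parts below.

\section{Monotonicity of scaled \(L^2\)-norms}\label{secmon}

For a one-form \(\alpha\), let \(k(\alpha)_{ij}=\nabla_i\alpha_j+\nabla_j\alpha_i\). Thus \(2\nabla\alpha=k(\alpha)+d\alpha\). For stationary forms \(\alpha,\xi\) on \(B_{2r}\), define the non-negative symmetric bilinear form
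\[
\cD_r(\alpha,\xi)=\frac{r^{-m}}{20}\int_{B_r}\Big(\langle k(\alpha_r),k(\xi_r)\rangle+\dv\alpha_r\,\dv\xi_r+4(\Ric+g)(\alpha_r,\xi_r)\Big)\phi_r^5 .
\]
We write \(\cD(r)=\cD_r(\alpha,\alpha)\), and set
\[
z_r=\iota_Y\eta-2\alpha_r,\qquad Q(r)=(z_r,\alpha_r)_r,\qquad E(r)=\frac{r^{-m}}{20}\int_{B_r}|\eta|^2\phi_r^5 .
\]
Here \(|k|^2=\sum_{i,j}k_{ij}^2\) and \(|\eta|^2=\sum_{i<j}\eta_{ij}^2\). For a rotation of Euclidean space about \(x\), both \(z_r\) and \(k(\alpha_r)\) vanish.

\begin{proposition}\label{identities}
Let \(\alpha,\xi\) be stationary on \(B_{2r}\), with \(r\leq1\), and let \(\delta=\delta(4r)\). Write \(A^\xi\) for the function \(A\) associated with \(\xi\). Then
\begin{gather}
E(r)=A(r)+Q(r)/2,\label{id1}\\
\left|(z_r,\xi_r)_r-\cD_r(\alpha,\xi)\right|\leq C\delta\sqrt{A(2r)A^\xi(2r)} .\label{id2}
\end{gather}
If \(A\) is differentiable at \(r\), then
\begin{equation}\label{id3}
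rA'(r)\geq\cD(r)+Q(r)-C\delta^2A(2r).
\end{equation}
\end{proposition}

\begin{proof}
Rescale to \(r=1\), assume that \(A(2),A^\xi(2)\leq1\), and write \(k=k(\alpha_1)\). Since \(\nabla\phi^5=-10\phi^4Y\) and \(d^*\eta=0\), we have \(d^*(\phi^5\eta)=10\phi^4\iota_Y\eta\). Pairing this with \(\alpha_1\) gives \(2E=(\iota_Y\eta,\alpha_1)_1\), which is \eqref{id1}.

By the Ricci identity and \(d^*\eta=0\), we have \(\dv k=2\,d\dv\alpha_1+2\Ric(\alpha_1)\) in the sense of distributions. By \eqref{gauge}, \(\dv(\phi^5\xi_1)=-\frac14\phi^5\dv\xi_1\). Therefore
\begin{equation}\label{yano}
\begin{aligned}
\int k(Y,\xi_1)\phi^4
&=\frac1{10}\int\Big(\tfrac12\langle k,k(\xi_1)\rangle+\langle\dv k,\xi_1\rangle\Big)\phi^5\\
&=\frac1{20}\int\Big(\langle k,k(\xi_1)\rangle+\dv\alpha_1\dv\xi_1+4\Ric(\alpha_1,\xi_1)\Big)\phi^5\\
&=\cD_1(\alpha,\xi)+O(\delta^2).
\end{aligned}
\end{equation}

Let \(X\) and \(S\) be as in Lemma \ref{blem}. Differentiating \(\langle\alpha_1,X\rangle\), we find
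\[
\iota_X\eta-2\alpha_1=k(X,\cdot)+2S(\alpha_1,\cdot)-2\,d\langle\alpha_1,X\rangle .
\]
The last term is orthogonal to \(\xi_1\), so
\[
(z_1,\xi_1)_1=\int\Big(k(Y,\xi_1)+(k-\eta)(X-Y,\xi_1)+2S(\alpha_1,\xi_1)\Big)\phi^4 .
\]
By Lemmas \ref{blem} and \ref{gaugelem}, the second and third terms contribute \(O(\delta)\). With \eqref{yano}, this proves \eqref{id2}.

Finally, \(A(s)\leq(\alpha_1,\alpha_1)_s\) for \(s\leq1\), with equality at \(s=1\). Comparing left derivatives,
\begin{align*}
A'(1)&\geq-(m+2)A(1)-\int|\alpha_1|^2\langle Y,\nabla\phi^4\rangle\\
&=\int\left(Y(|\alpha_1|^2)-2|\alpha_1|^2\right)\phi^4-\int|\alpha_1|^2\phi^4\,d\mu .
\end{align*}
The last integral is \(O(\delta^2)\) by Lemma \ref{gaugelem}. Moreover,
\[
Y(|\alpha_1|^2)-2|\alpha_1|^2=k(Y,\alpha_1)+\langle z_1,\alpha_1\rangle .
\]
So \eqref{id3} follows from \eqref{yano} with \(\xi=\alpha\).
\end{proof}

Taking \(\xi=\alpha\) in \eqref{id2}, we obtain
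\begin{gather}
rA'(r)\geq2\cD(r)-C\delta(4r)A(2r),\label{mon}\\
A(r)\leq E(r)+C\delta(4r)A(2r).\label{poin}
\end{gather}
Lower bounds for \(A'\) can be integrated, because \(r^{m+2}A\) is non-decreasing.

\begin{corollary}\label{growth}
If \(\alpha\) is stationary on \(B_R\) and \(r\leq R\leq1\), then
\[
A(r)\leq C\exp\left(C\sqrt{\log(R/r)}\right)A(R).
\]
Consequently, if \(\alpha\) is stationary on \(B(x,4r)\) and \(\epsilon>0\), then
\begin{equation}\label{morrey}
a(y,s)+\|\eta\|_{2;y,s}\leq C_\epsilon\,(r/s)^\epsilon\,a(x,4r)\qquad\text{for }y\in B(x,3r),\ s\leq r/2 .
\end{equation}
\end{corollary}

\begin{proof}
Let \(A^*(r)=\sup_{[r,R]}A\). By \eqref{mon},
\[
A^*(r)\leq CA(R)+C\int_r^R\delta(4s)A^*(s)\frac{ds}s .
\]
By Lemma \ref{deltalem} and the Cauchy--Schwarz inequality, \(\int_r^R\delta(4s)\,ds/s\leq C\sqrt{\log(R/r)}\). Gronwall's inequality gives the first statement. For the second, apply the first on \(B(y,r)\) and use Lemma \ref{gaugelem}.
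\end{proof}

\section{Proof of Theorem \ref{thmCZ}}\label{secCZ}

\subsection{Higher integrability}\label{secLp}

\begin{proposition}\label{Lp}
Let \(2\leq p<\infty\) and \(r\leq1\). If \(\alpha\) is stationary on \(B(x,4r)\), then
\[
\|d\alpha\|_{p;x,r}\leq C\,a(x,4r).
\]
\end{proposition}

A bound on averages such as \eqref{morrey} does not by itself give higher integrability. The additional input is the following equation, in which no curvature appears.

\begin{lemma}\label{complem}
Let \(\eta\) be a closed and coclosed two-form, and let \(h_1,h_2\) be harmonic functions. Then \(\zeta=\eta(\nabla h_1,\nabla h_2)\) satisfies \(\Delta\zeta=\dv U\), where
\[
|U|\leq C|\eta|\left(|\nabla h_1||\nabla^2h_2|+|\nabla h_2||\nabla^2h_1|\right).
\]
\end{lemma}

\begin{proof}
Let \(X_i=\nabla h_i\) and \(\xi_i=\iota_{X_i}\eta=-d^*(h_i\eta)\). Both are divergence free. By Cartan's formula,
\[
d\zeta=\mathcal L_{X_2}\xi_1-\mathcal L_{X_1}\xi_2+\iota_{[X_1,X_2]}\eta .
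\]
The one-form \(\mathcal L_{X_i}\xi_j\) is dual to the vector field \([X_i,\xi_j]+2\nabla^2h_i(\xi_j,\cdot)\). The bracket of two divergence free fields is divergence free, so the terms \([X_i,\xi_j]\) drop out when we take the divergence.
\end{proof}

Fix a small \(\tau>0\). We say that \(B(y,s)\) is \emph{split} if, after rescaling to \(s=1\), there are harmonic functions \(h_1,\ldots,h_m\) on \(B(y,3)\) with \(|\nabla h_i|\leq C(m)\) and
\[
\int_{B(y,3)}\Big(|\Gamma-I|^2+\sum_i|\nabla^2h_i|^2\Big)\leq\tau,\qquad\Gamma_{ij}=\langle\nabla h_i,\nabla h_j\rangle .
\]
We say that \(B(x,r)\) is \emph{good} if every \(B(y,s)\) with \(d(x,y)+4s\leq4r\) is split.

Suppose that a much larger concentric ball, of small radius, is close to a Euclidean ball in the scale invariant Gromov--Hausdorff sense. Then \(B(x,r)\) is good, by volume convergence \cite{Col}, volume comparison, and the construction of splitting functions in \cite{CC96}. Cheeger--Naber \cite[Theorem 1.3]{CN} show that, outside a subset of a unit ball of volume \(C_\epsilon r^{2-\epsilon}\), every point is the center of a ball of radius at least \(r\) which is \(\epsilon\)-close to a cone splitting off \(\R^{m-1}\). Such a ball is close to a Euclidean one, since non-collapsed limits have no singularities in codimension one \cite{CC97}. Hence
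\begin{equation}\label{CNeq}
\vol\{y\in B(x,1):\ B(y,r)\text{ is not good}\}\leq C(\tau)\,r .
\end{equation}

\begin{proof}[Proof of Proposition \ref{Lp}]
\emph{Step 1: split balls.} Let \(B(y,s)\) be split, and let \(\alpha\) be stationary on \(B(y,4s)\). We claim that there are balls \(B(y_j,s_j)\), with \(y_j\in B(y,s)\) and \(s_j\leq s/2\), such that
\begin{equation}\label{step1}
\sum_js_j^{m-1}\leq C(m,v)\,\tau s^{m-1},\qquad\int_{B(y,s)\setminus\bigcup B(y_j,s_j)}|\eta|^p\leq Cs^m\,a(y,4s)^p .
\end{equation}
Assume that \(s=1\) and \(a(y,4)\leq1\). Suppose that \(|\Gamma-I|>1/2\) at \(w\in B(y,1)\). The mean of \(\Gamma\) on \(B(w,1/10)\) is within \(1/4\) of \(I\). Summing the Poincar\'e inequality over the radii \(t=2^{-l}/10\), we find one of them for which \(\int_{B(w,t)}|\nabla\Gamma|^2\geq ct^{m-1}\). Vitali's lemma now gives balls that satisfy the first inequality in \eqref{step1}, and outside which \(|\Gamma-I|\leq1/2\).

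It remains to bound each \(\zeta=\eta(\nabla h_i,\nabla h_j)\) in \(L^p(B(y,1))\). Let \(\chi\) be a cut-off function supported in \(B(y,2)\) and equal to \(1\) on \(B(y,1)\). By Lemma \ref{complem},
\[
\Delta(\chi\zeta)=\dv(\chi U+2\zeta\nabla\chi)-\langle\nabla\chi,U\rangle-\zeta\Delta\chi ,
\]
and \(U\) and \(\zeta\) are bounded in \(L^1\). By the dual of the gradient bound for \(P_t\),
\[
\|P_t(\chi\zeta)-\chi\zeta\|_{L^1}\leq C\sqrt t .
\]
On the other hand, the Gaussian bound and \eqref{morrey}, with \(\epsilon=1/(2p)\), give \(|P_t(\chi\zeta)|\leq C_1t^{-1/(4p)}\) on \(B(y,1)\). So the set where \(|\zeta|>2C_1t^{-1/(4p)}\) has volume at most \(C\sqrt t\). This bounds \(\zeta\) in weak \(L^{2p}\), and proves the claim.

\emph{Step 2: good balls.} Let \(B(x,r)\) be good and let \(\alpha\) be stationary on \(B(x,8r)\). Assume that \(r=1\) and \(a(x,8)\leq1\). Let \(K\) be the supremum of \(s^{1-m}\int_{B(y,s)}|\eta|^p\) over all balls with \(d(x,y)+4s\leq4\). It is finite because \(\eta\) is smooth. For any such ball, \(a(y,4s)^p\leq C/s\) by \eqref{morrey}, and the balls \(B(y_j,s_j)\) of Step 1 belong to the same family. Thus \eqref{step1} gives \(K\leq C+C(m,v)\tau K\). We fix \(\tau\) so that the last term can be absorbed. Undoing the scaling, \(\|\eta\|_{p;x,r}\leq Ca(x,8r)\).

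\emph{Step 3: arbitrary balls.} Assume that \(r=1\) and \(a(x,4)\leq1\). Let \(W_l\) be the set of \(y\in B(x,1)\) for which \(l\) is the least integer \(\geq4\) such that \(B(y,2^{-l})\) is good. These sets cover \(B(x,1)\), and \(\vol W_l\leq C2^{-l}\) by \eqref{CNeq}. We can cover \(W_l\) by \(C2^{lm}\) good balls of radius \(2^{-l}\). Step 2, with exponent \(2p\), and \eqref{morrey} give \(\int_{W_l}|\eta|^{2p}\leq C2^{2p\epsilon l}\). By the Cauchy--Schwarz inequality, \(\int_{W_l}|\eta|^p\leq C2^{(p\epsilon-1/2)l}\). We take \(\epsilon=1/(4p)\) and sum over \(l\).
\end{proof}

\subsection{Poisson's equation}
From now on \(M\) is K\"ahler and \(m=2n\). Let \(\alpha=d^cu\), \(\eta=dd^cu\) and \(f=\Delta u\). On a ball \(B(x,s)\) we can write \(u=u_0+u_1\), with \(u_0\) harmonic and \(u_1\in W^{1,2}_0\). Then
\begin{equation}\label{replace}
s^{-1}\|du_1\|_{2;x,s}+\|\nabla^2u_1\|_{2;x,s/2}\leq C\|f\|_{2;x,s}.
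\end{equation}

\begin{lemma}\label{alem}
For \(r\leq1\) we have
\[
a(x,r)\leq Ca(x,1)+C\sup_{r\leq s\leq1}\left(\|\eta\|_{2;x,s}+\|f\|_{2;x,s}\right).
\]
\end{lemma}

\begin{proof}
Apply \eqref{poin} to \(d^cu_0\) at radius \(s/2\), and use \eqref{replace}. This gives
\[
a(x,s/4)\leq C\left(\|\eta\|_{2;x,s}+\|f\|_{2;x,s}\right)+C\delta(2s)^{1/2}a(x,s).
\]
Iterate along the radii \(s=4^lr\). By Lemma \ref{deltalem}, the coefficient \(C\delta(2s)^{1/2}\) is always bounded, and it exceeds \(1/2\) for a bounded number of these radii.
\end{proof}

We now prove Theorem \ref{thmCZ}. The case \(p=2\) is Bochner's estimate, so let \(p>2\). Using a cut-off function and \eqref{grad}, we can assume that \(u\) has compact support in \(B(o,2)\) and \(\|f\|_{L^p}\leq1\). Then \(du\) and \(\eta\) are bounded in \(L^2\).

Let \(N\geq1\) and \(0<\theta<1\) be constants to be chosen. Let \(J(x,s)\) be the mean of \(|\eta|^2+\theta^{-2}f^2\) on \(B(x,s)\). There is \(\lambda_0=C/\theta\) such that \(J(x,s)<\lambda_0^2\) for \(1/20\leq s\leq1\). Let \(\lambda\geq\lambda_0\). If \(|\eta(x)|>\lambda\), there is a largest \(s<1/20\) with \(J(x,s)=\lambda^2\). Among these balls choose disjoint ones \(B^j=B(x_j,s_j)\) such that the balls \(5B^j\) cover \(\{|\eta|>\lambda\}\).

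By Lemma \ref{alem}, \(a(x_j,20s_j)\leq C\lambda\). Decompose \(u=u_0+u_1\) on \(20B^j\), and let \(\eta_i=dd^cu_i\). By \eqref{replace} and Proposition \ref{Lp},
\[
\int_{5B^j}|\eta_1|^2\leq C\theta^2\lambda^2\vol B^j,\qquad\int_{5B^j}|\eta_0|^{p+1}\leq C\lambda^{p+1}\vol B^j .
\]
Where \(|\eta|>2N\lambda\), we have \(|\eta|^2\leq4|\eta_1|^2+4(N\lambda)^{1-p}|\eta_0|^{p+1}\). Also, \(J(x_j,s_j)=\lambda^2\) implies
\[
\lambda^2\vol B^j\leq2\int_{B^j\cap\{|\eta|>\lambda/2\}}|\eta|^2+2\theta^{-2}\int_{B^j\cap\{|f|>\theta\lambda/2\}}f^2 .
\]
Summing over \(j\),
\[
\int_{\{|\eta|>2N\lambda\}}|\eta|^2\leq C(\theta^2+N^{1-p})\left(\int_{\{|\eta|>\lambda/2\}}|\eta|^2+\theta^{-2}\int_{\{|f|>\theta\lambda/2\}}f^2\right).
\]
Multiply by \(\lambda^{p-3}\) and integrate over \(\lambda\geq\lambda_0\). The result is
\[
\int|\eta|^p\leq C\left(N^{p-2}\theta^2+N^{-1}\right)\int|\eta|^p+C(N,\theta).
\]
We choose first \(N\) large and then \(\theta\) small, and absorb the first term on the right. \qed

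\section{Proof of Theorem \ref{thmSch}}\label{secSch}

On a K\"ahler surface, primitive \((1,1)\)-forms are anti-self-dual. For harmonic functions, Theorem \ref{thmSch} is therefore a consequence of the next result.

\begin{proposition}\label{asd}
Let \(n=2\) and \(R\leq1\). If \(d\alpha\) is anti-self-dual on \(B(x,R)\), then \(|d\alpha|(x)\leq Ca(x,R)\).
\end{proposition}

By scaling we can assume that \(R=1\) and \(A(1)\leq1\). We set \(r_0=1/16\) and
\[
Z(r)=(z_r,z_r)_r,\qquad A^*(r)=\sup_{[r,1]}A .
\]

\subsection{The cancellation}
An anti-self-dual form satisfies \(\rho^2|\eta|^2=2|\iota_Y\eta|^2\). Differentiating the definition of \(E\), and using \(\iota_Y\eta=z_r+2\alpha_r\) and \eqref{id1}, we get
\[
rE'=(\iota_Y\eta,\iota_Y\eta)_r-4E=Z+2Q .
\]
We use this identity to eliminate \(Q\) from \eqref{id3}:
\begin{equation}\label{cancel}
r(2A-E)'\geq2\cD-Z-C\delta(4r)^2A^*(r).
\end{equation}
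The error is now integrable with respect to \(dr/r\). It remains to show that \(\cD\) dominates \(Z\) on average, up to an error of the same order.

\begin{proposition}[Key step]\label{keystep}
For every \(\Lambda>1\) there is \(C_\Lambda\) such that, for \(r\leq r_0\),
\[
\int_{r/\Lambda}^rZ(s)\frac{ds}s\leq\frac14\int_{r/\Lambda}^r\cD(s)\frac{ds}s+300\,Z(2r)+C_\Lambda\,\delta(4r)^2A(16r).
\]
\end{proposition}

\begin{proof}
Let \(\delta=\delta(4r)\), rescale to \(r=1\), and assume that \(A(16)\leq1\). By Proposition \ref{Lp}, \(\|\eta\|_{L^{10}(B_2)}\leq C\). The left hand side is at most \(C_\Lambda\), so we can assume that \(\delta\) is small in terms of \(\Lambda\).

We first approximate \(z_s\) by the projection of a stationary form. Let \(\gamma=\iota_X\eta-2\alpha\), with \(X\) as in Lemma \ref{blem}. The form \(d\gamma=\mathcal L_X\eta-2\eta\) differs from the anti-self-dual form \(\nabla_X\eta\) by at most \(C|S||\eta|\). So its self-dual part satisfies
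\[
\|d^+\gamma\|_{L^{4/3}(B_2)}\leq C\delta .
\]
On self-dual forms, the Hodge Laplacian equals \(2d^+d^*\). On a K\"ahler surface with scalar curvature \(\mathrm{Scal}\), its Weitzenb\"ock term is zero on the K\"ahler form and \(\mathrm{Scal}/2\) on the orthogonal complement. Since \(\mathrm{Scal}\geq-4\delta^2\), this operator is coercive on \(W^{1,2}_0(B_2)\). Solve \(d^+d^*\sigma=d^+\gamma\) for a self-dual form \(\sigma\in W^{1,2}_0(B_2)\). The Sobolev embedding of \(W^{1,2}_0\) in \(L^4\) gives \(\|\nabla\sigma\|_{L^2}\leq C\delta\).

The form \(\xi=\gamma-d^*\sigma\) has anti-self-dual differential, so it is stationary. Since \(\|X-Y\|_{L^{5/2}}\leq C\delta\), H\"older's inequality gives
\[
\|\xi-(\iota_Y\eta-2\alpha)\|_{L^2(B_2)}\leq C\delta .
\]
The form \(\iota_Y\eta\) is orthogonal to exact forms with respect to \((\cdot,\cdot)_s\), because \(\phi_s^4\iota_Y\eta\) is a constant multiple of \(d^*(\phi_s^5\eta)\). Hence \(z_s\) is the projection of \(\iota_Y\eta-2\alpha\), and
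\begin{equation}\label{zxi}
(z_s-\xi_s,z_s-\xi_s)_s\leq Cs^{-6}\delta^2\qquad\text{for }s\leq2 .
\end{equation}
In particular, \(H:=A^\xi(2)\leq2Z(2)+C\delta^2\).

Let \(1/\Lambda\leq s\leq1\). By \eqref{zxi}, \eqref{id2} and the Cauchy--Schwarz inequality for \(\cD_s\),
\begin{align*}
Z(s)&\leq2(z_s,\xi_s)_s+C_\Lambda\delta^2\\
&\leq2\cD_s(\alpha,\xi)+C_\Lambda\delta\sqrt H+C_\Lambda\delta^2\\
&\leq\tfrac14\cD(s)+4\cD_s(\xi,\xi)+C_\Lambda\delta\sqrt H+C_\Lambda\delta^2 .
\end{align*}
Applying \eqref{mon} to \(\xi\), we have
\[
2\int_{1/\Lambda}^1\cD_s(\xi,\xi)\frac{ds}s\leq A^\xi(1)+C_\Lambda\delta H\leq65H .
\]
The point is that this last constant does not depend on \(\Lambda\). Integrating the bound for \(Z(s)\), and using \(C_\Lambda\delta\sqrt H\leq H+C_\Lambda^2\delta^2\), we obtain the statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{asd}]
For \(r\leq r_0\), put
\[
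I(r)=1+\int_r^{r_0}\delta(4s)^2A^*(s)\frac{ds}s .
\]
We will use that \(A^*(s)\leq(r/s)^6A^*(r)\) for \(s\leq r\), and that \(A\), \(E\), \(Z\) and \(\cD\) are bounded on any fixed compact subinterval of \((0,1/2]\).

Take \(\log\Lambda=600\), and integrate Proposition \ref{keystep} over the radii in \([r,r_0]\) with respect to logarithmic measure. By Fubini's theorem,
\[
600\int_r^{r_0}Z\frac{ds}s\leq150\int_{r/\Lambda}^{r_0}\cD\frac{ds}s+300\int_r^{r_0}Z\frac{ds}s+CI(r).
\]
By \eqref{mon}, \(\int_{r/\Lambda}^r\cD\,ds/s\leq(\frac12+C\delta(4r))A^*(r)\). Therefore
\[
\int_r^{r_0}Z\frac{ds}s\leq\frac12\int_r^{r_0}\cD\frac{ds}s+\Big(\frac14+C\delta(4r)\Big)A^*(r)+CI(r).
\]
Now integrate \eqref{cancel} from \(r\) to \(r_0\). At the lower endpoint, \eqref{id1} and \eqref{id2} give \(2A-E=A-Q/2\geq A-\cD/2-C\delta(4r)A^*\). We conclude that
\[
A(r)\leq\frac12\cD(r)+\Big(\frac14+C\delta(4r)\Big)A^*(r)+CI(r).
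\]

Let \(r\leq r_0/6\), and average this inequality over \([r,er]\) with respect to \(ds/s\). By \eqref{mon}, up to errors \(C\delta(12r)A^*(r)\), the average of \(A\) is at least \(A(r)\) and the average of \(\cD\) is at most \(A^*(r)/2\). Thus
\[
A(r)\leq\Big(\frac12+C\delta(12r)\Big)A^*(r)+CI(r).
\]
We have \(C\delta\leq\frac14+C^2\delta^2\), and
\[
\delta(12r)^2A^*(r)\leq C\int_{3r}^{6r}\delta(4s)^2A^*(s)\frac{ds}s\leq CI(r).
\]
Hence \(A\leq\frac34A^*+CI\). Both \(A^*\) and \(I\) are non-increasing, so \(A^*\leq CI\). Gronwall's inequality and Lemma \ref{deltalem} now give \(A^*\leq C\). By Lemma \ref{gaugelem}, \(\|\eta\|_{2;x,r}\leq C\) for all small \(r\), and we let \(r\to0\).
\end{proof}

\subsection{Poisson's equation}\label{secdini}
By Proposition \ref{asd} and \eqref{grad}, a harmonic function \(h\) on \(B(x,r)\) satisfies
\begin{equation}\label{harm}
|\dd h|(x)\leq Cr^{-2}\|h\|_{1;x,r}.
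\end{equation}
We deduce Theorem \ref{thmSch} from \eqref{harm} by an argument that is valid in any dimension. Let \(w=u-f(x)\rho^2/(2m)\), so that
\[
\Delta w=(f-f(x))\,dV+m^{-1}f(x)\,\mu .
\]
For \(l\geq1\), let \(r_l=2^{-l}\), and let \(h_l\) be the harmonic function on \(B_{r_l}\) with \(h_l-w\in W^{1,2}_0\). By \eqref{stamp},
\[
r_l^{-2}\|h_l-w\|_{1;x,r_l}\leq C\epsilon_l,\qquad\epsilon_l=\sup_{B_{r_l}}|f-f(x)|+|f(x)|\,\delta(r_l)^2 .
\]
By \eqref{harm}, \(|\dd(h_{l+1}-h_l)|(x)\leq C\epsilon_l\) and \(|\dd h_1|(x)\leq C(\epsilon_1+\|w\|_{1;x,r_1})\). Near \(x\) the function \(w\) is smooth, and \(\Delta w(x)=0\). So \(\dd h_l(x)\to\dd w(x)\) by the classical Schauder estimate. The sum of the \(\epsilon_l\) is bounded by the right hand side in Theorem \ref{thmSch}, and \(|\dd\rho^2|(x)\) is a dimensional constant. This completes the proof. \qed

\subsection{K\"ahler metrics with cone singularities}\label{seccone}
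Let \(\psi\) be a smooth function on a compact K\"ahler manifold \((M,\ho)\), such that
\begin{equation}\label{class}
i\dd\psi\geq-K\ho,\qquad\|e^{-\psi}\|_{L^q}\leq K,\qquad\int_Me^{-\psi}\ho^n=\int_M\ho^n ,
\end{equation}
where \(q>1\). Then, with constants that depend only on \(M,\ho,K\) and \(q\),
\begin{equation}\label{geom}
\omega_\psi\geq c\,\ho,\qquad\Ric(\omega_\psi)\geq-C\omega_\psi,\qquad\mathrm{diam}(M,\omega_\psi)\leq C .
\end{equation}
These are known consequences of Ko\l odziej's estimates and the Chern--Lu inequality; see \cite[Sections 2 and 6]{GSS}. The total volume is fixed, so \eqref{hyp} holds at every point after a uniform scaling. The Poincar\'e inequality on \(M\) bounds the \(L^2\) norm of a function of zero mean by that of its Laplacian. Theorems \ref{thmCZ} and \ref{thmSch} therefore give the estimates in items (1) and (2) of Corollary \ref{cor}, uniformly over \eqref{class}. Here we use that, by \eqref{geom}, H\"older norms with respect to \(\omega_\psi\) are controlled by those with respect to \(\ho\).

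\begin{proof}[Proof of Corollary \ref{cor}]
In \eqref{divpsi}, replace \(|s_a|^2\) by \(|s_a|^2+\epsilon\) and add a normalizing constant. The resulting functions satisfy \eqref{class} uniformly. On compact subsets of \(M\setminus D\), the associated metrics \(\omega_\epsilon\) are uniformly equivalent to \(\ho\), by \eqref{geom} and the equation. So they converge smoothly there to \(\omega_\psi\), by the Evans--Krylov theorem and stability \cite{Ko}. For smooth \(f\), we solve Poisson's equation for \(\omega_\epsilon\), after subtracting the mean of \(f\), and let \(\epsilon\to0\). This proves (1) and (2) for smooth \(f\), and the general case follows by approximation.

For (3), choose smooth, uniformly quasi-plurisubharmonic functions \(\psi_k\) decreasing to \(\psi\), see \cite{BK}. For \(0\leq t\leq1\), write \(\omega_t=\omega_{\psi_k+tF}=\ho+i\dd\varphi_t\). Differentiating the Monge--Amp\`ere equation gives \(\mathrm{tr}_{\omega_t}i\dd\dot\varphi_t=-F+\text{constant}\). By the uniform version of (2), \(|\p_t\omega_t|_{\omega_t}\leq C\), independently of \(k\) and \(t\). Hence \(e^{-C}\omega_0\leq\omega_1\leq e^C\omega_0\). As \(k\to\infty\) the potentials converge uniformly \cite{Ko}, so these inequalities pass to the limit.
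\end{proof}

\section{Proof of Theorem \ref{thmEx}}\label{secEx}

Taking products with a flat torus, we can assume that \(n=3\). Let \(M=(\C P^1)^3\) and let \(o\) be the origin of \(\C^3\subset M\). Fix a torus invariant product metric \(\ho\) that is Euclidean on the unit polydisc \(\mathbf D\). We write \(\one=(1,1,1)\). Products and reciprocals of vectors in \(\R^3\) are taken entry by entry, and a dot denotes the scalar product.

\subsection{Toric metrics at small scales}
Let \(\psi\) be smooth and torus invariant, and assume \eqref{class}. On the open orbit, put \(x_i=\log|z_i|^2\) and \(\theta_i=\arg z_i\). There we can write \(\omega_\psi=i\dd\varphi(x)\), with \(\varphi\) convex. We normalize \(\varphi\) so that the moment map \(y=\nabla\varphi\) vanishes at \(o\), and define \(\Phi\) by
\[
\det D^2\varphi=e^{-\Phi}.
\]
On \(\mathbf D\) we have \(\Phi=\psi-\sum_ix_i+\text{constant}\). Let \(G(y)\) be the Legendre transform of \(\varphi\), so \(x=\nabla G\). Let \((G_{ij})\) be its Hessian, with inverse \((G^{ij})=D^2\varphi\). Then
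\begin{equation}\label{toric}
g=\tfrac12G_{ij}\,dy_idy_j+2G^{ij}\,d\theta_id\theta_j,\qquad dV=dy\,d\theta,\qquad\tfrac12\Delta y_i=\frac{\p G^{ij}}{\p y_j}=-\frac{\p\Phi}{\p x_i}.
\end{equation}
The position of the small balls centered at \(o\), in the complex coordinates, is recorded by the path
\[
P(s)=\nabla G(e^{-s}\one).
\]

\begin{lemma}\label{toriclem}
Assume in addition that \(|D^l\Phi|\leq K_l\) on \(\R^3\) for all \(l\geq1\). The following hold, with constants that depend only on \(K,q\) and the \(K_l\).
\begin{enumerate}
\item There is \(s_0\) such that \(|P(s_0)|\leq C\) and, for \(s\geq s_0\), the orbit \(\{x=P(s)\}\) lies in \(\frac12\mathbf D\) and \(D^2G(e^{-s}\one)\leq Ce^s\). In particular, \(|P'(s)|\leq C\).
\item For every \(\epsilon>0\) there is \(R\) with the following property. For all \(s\geq s_0\) outside a set of measure at most \(C(\epsilon)\), the vector \(-1/P'(s)\) lies within \(\epsilon\) of the convex hull of \(\{-\nabla\Phi(x):|x-P(s)|\leq R\}\).
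\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\rho=d(o,\cdot)\) and \(|y|=\sum_iy_i\). The functions \(y_i\) are non-negative, bounded, and have bounded Laplacian. The Harnack inequality and \eqref{grad}, on a ball of radius \(c\sqrt{y_i}\), give \(|\nabla y_i|^2\leq Cy_i\). Hence
\begin{equation}\label{Glower}
(G^{ij})\leq C\,\mathrm{diag}(y),\qquad D^2G\geq c\,\mathrm{diag}(1/y).
\end{equation}
Since \(\sqrt{y_i}\) is Lipschitz, \(|y|\leq C\rho^2\). For the same reason, the \(r\)-neighborhood of \(\{|y|\leq r^2\}\) has volume at most \(Cr^6\). By non-collapsing, the connected set \(\{|y|\leq r^2\}\) is covered by a bounded number of balls of radius \(2r\). So also \(\rho^2\leq C|y|\). As \(\omega_\psi\geq c\ho\), the orbit \(\{x=P(s)\}\) lies in \(\frac12\mathbf D\) for large \(s\).

We claim that \(\Lambda(r)=\inf_{t\in\R}\|x_i-t\|_{6/5;o,r}\) is uniformly bounded. For \(r\) bounded below, this follows from the \(L^q\) bound on the volume form, which in fact bounds \(x_i\) in \(L^{6/5}(M)\). For small \(r\), multiply the metric and \(y\) by \(r^{-2}\). Let \(\chi(y)\) be a cut-off function equal to \(1\) on \(B_1\). We use the Sobolev--Poincar\'e inequality, the identity \(|\nabla x_i|^2=2G_{ii}=2\,\p x_i/\p y_i\), and an integration by parts. For any \(t\in\R\),
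\begin{align*}
\Lambda(r)^2\leq C\left(\int_{B_1}\sqrt{G_{ii}}\right)^2&\leq C\int\chi\,y_i^{9/10}G_{ii}\,dy\\
&=-C\int(x_i-t)\,\frac{\p}{\p y_i}\big(\chi\,y_i^{9/10}\big)\,dy .
\end{align*}
Since \(y_i^{-1/10}\) is locally in \(L^6\), we get \(\Lambda(r)^2\leq C\Lambda(Cr)\). The claim follows by iteration.

Let \(G_s(y)=e^sG(e^{-s}y)\), which corresponds to the metric \(e^sg\). It satisfies
\[
\det D^2G_s=\exp\left(\Phi(\nabla G_s)-3s\right).
\]
By the claim and convexity, \(\nabla G_s-P(s)\) is bounded on each compact subset of \((0,\infty)^3\), uniformly for large \(s\). In the same way, \(|P(s_0)|\leq C\). Since \(\Phi\) is Lipschitz, \(\det D^2G_s\) is comparable to a constant on such a compact set. The gradient bound controls this constant from above, and \eqref{Glower} controls it from below. By \eqref{Glower} again, \(D^2G_s\) is locally bounded above and below. The Evans--Krylov--Caffarelli estimate \cite{CaC} and Schauder theory then bound all its derivatives locally. Since \(P'(s)=-D^2G_s(\one)\one\), this proves (1).

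For (2), we discard the \(s\) for which \(s\leq2\log R\) or \(\delta(Re^{-s/2})>R^{-4}\), where \(\delta\) is computed at \(o\). By Lemma \ref{deltalem}, their measure is bounded in terms of \(R\). If the statement fails for every \(R\), we obtain a sequence of metrics, and of values \(s\to\infty\) violating it, along which \(\delta(R'e^{-s/2})\to0\) for each fixed \(R'\).

Along a subsequence, and modulo affine functions, \(G_s\) converges smoothly on \((0,\infty)^3\). Call the limit \(G\). The functions \(e^s\rho^2/2\) converge to a function \(b(y)\) comparable to \(|y|\). By Lemma \ref{blem}, \(\nabla^2b=g\) for the limit metric. So the vector field \(\nabla b=2\sum_j(\p b/\p y_j)\,\p/\p x_j\) is real holomorphic. Its coefficients are real, hence constant. Thus \(b=\lambda\cdot y\), with all \(\lambda_i>0\).

The identity \(\mathcal L_{\nabla b}\,\omega=2\omega\), with \(\omega=\sum dy_i\wedge d\theta_i\), shows that \(G^{ij}\lambda_j-y_i\) is constant. By \eqref{Glower}, the constant is zero. Hence \(D^2G(\one)\one=\lambda\), that is, \(P'(s)\to-\lambda\). Finally, by \eqref{Glower} we can integrate by parts on the octant:
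\[
\int\frac{\p G^{ij}}{\p y_j}\,e^{-b}\,dy=\int y_i\,e^{-b}\,dy=\frac1{\lambda_i}\int e^{-b}\,dy .
\]
By \eqref{toric}, this expresses \(1/\lambda\) as an average of limits of the bounded vectors \(-\nabla\Phi(\nabla G_s(y))\). Since \(\nabla G_s-P(s)\) is locally bounded, we have a contradiction.
\end{proof}

\subsection{Conclusion of the proof}
Consider finitely many affine functions \(\ell_j(p)=c_j-\beta^j\cdot p\) on \(\R^3\), for \(0\leq j\leq J\), with
\begin{equation}\label{ells}
\beta^j\in[1/100,1/2]^3,\qquad c_0=0,\qquad c_j<0\ \text{ for }j\geq1 .
\end{equation}
Let \(\mathcal S(p)\) be the convex hull of those \(\beta^j\) for which \(\ell_j(p)\) is maximal. A \emph{trajectory} is a Lipschitz path \(p(\sigma)\) whose derivative lies, almost everywhere, in the convex hull of \(\{-1/\beta:\beta\in\mathcal S(p(\sigma))\}\). The following is proved in Appendix \ref{app}.

\begin{proposition}\label{flow}
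For every \(N\) there are affine functions as in \eqref{ells}, a unit vector \(\nu\), and \(T>0\) with the following property. For all small \(t>0\), any trajectories \(p_0\) and \(p_t\) that start at \(0\) and at \(t\nu\) satisfy \(|p_t(T)-p_0(T)|\geq Nt\).
\end{proposition}

Suppose that Theorem \ref{thmEx} is false for \(n=3\). Then \eqref{harm} holds on closed K\"ahler threefolds, with \(C=C(v)\). By Section \ref{secdini}, so does the estimate of Theorem \ref{thmSch}. Take the data of Proposition \ref{flow}. We will bound \(N\) by a universal constant, which is absurd.

Let \(s_i\) be a defining section of \(\{z_i=0\}\), with an invariant Hermitian norm pulled back from the \(i\)-th factor, such that \(|s_i|=|z_i|\) when \(|z_i|\leq1\). For large \(L\) and small \(t\geq0\), define
\[
\psi_t=\log\sum_{j=0}^Je^{Lc_j}\prod_{i=1}^3\left(e^{tL\nu_i}|s_i|^2+e^{-L^2}\right)^{1-\beta_i^j}+\text{constant},
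\]
where the constant normalizes the total volume. We index the corresponding objects by \(t\). Because the exponents \(1-\beta^j_i\) lie in \([0,1]\), we have \(i\dd\psi_t\geq-K\ho\) and \(|D^l\Phi_t|\leq K_l\) with universal constants, and also \(|\p_t\psi_t|\leq CL\). For \(t\) in a small interval, the term \(j=0\) dominates the sum as \(L\to\infty\), uniformly on compact subsets of the open orbit. So for large \(L\) we have
\[
e^{-\psi_t}\leq C\prod_i|s_i|^{2\beta^0_i-2}.
\]
Thus \eqref{class}, \eqref{geom} and Lemma \ref{toriclem} hold with universal constants.

Consider the smooth function \(u=\p_t\varphi_t-L\,\nu\cdot y\) on \(M\). By \eqref{toric},
\[
\tfrac12\Delta u=-\p_t\Phi_t+L\,\nu\cdot\nabla\Phi_t .
\]
This is \(O(L)\), so the oscillation of \(u\) is \(O(L)\). On \(\mathbf D\) we have \(\Phi_t(x)=\Psi(x+tL\nu)+\text{constant}\), for a function \(\Psi\) that does not depend on \(t\). So \(\Delta u\) is constant on \(\mathbf D\). By \eqref{geom}, the distance from \(\frac12\mathbf D\) to \(\p\mathbf D\) is bounded below. The assumed Schauder estimate therefore gives \(|\dd u|\leq CL\) on \(\frac12\mathbf D\).

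In particular, \(|\p^2u/\p x_i^2|\leq CL\,\p^2\varphi_t/\p x_i^2\) there. Integrating from \(x_i=-\infty\), we get \(|\p u/\p x_i|\leq CLy_i\). Now differentiate the identity \(\nabla\varphi_t(P_t(s))=e^{-s}\one\) with respect to \(t\):
\[
\p_tP_t(s)+L\nu=-D^2G_t(e^{-s}\one)\,\nabla_xu(P_t(s)).
\]
By Lemma \ref{toriclem}(1), the right hand side is \(O(L)\) for all \(s\geq s_0\). Hence the paths
\[
p_t^L(\sigma)=L^{-1}P_t(L\sigma)+t\nu,\qquad\sigma\geq s_0/L,
\]
satisfy \(|p^L_t-p^L_0|\leq Ct\).

Fix a small \(t>0\). By Lemma \ref{toriclem}(1), along a sequence \(L\to\infty\) the paths \(p_0^L\) and \(p_t^L\) converge to Lipschitz paths \(p_0\) and \(p_t\), which start at \(0\) and at \(t\nu\). Let \(\sigma>0\). The formula for \(\psi_t\) shows that \(-\nabla\Phi_t(x)\) is close to \(\mathcal S(p_t(\sigma))\) whenever \(L\) is large, \(x/L+t\nu\) is close to \(p_t(\sigma)\), and the orbit of \(x\) lies in \(\mathbf D\). This applies to all \(x\) within a fixed distance of \(P_t(s)\), for \(s/L\) close to \(\sigma\), because the orbits \(\{x=P_t(s)\}\) converge uniformly to \(o\) as \(s\to\infty\). So \(p_t\) is a trajectory by Lemma \ref{toriclem}(2), and likewise \(p_0\). We conclude that
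\[
Nt\leq|p_t(T)-p_0(T)|\leq Ct ,
\]
with \(C\) independent of \(N\). This contradiction proves the theorem. \qed

\appendix

\section{The piecewise linear flow}\label{app}

\subsection{Crossing a wall}
Let \(\beta^0,\ldots,\beta^J\) be vectors with positive entries. Assume that each ratio \(\kappa=\beta^{j+1}/\beta^j\) satisfies
\begin{equation}\label{adm}
\sum_i1/\kappa_i<3 .
\end{equation}
By the inequality of arithmetic and geometric means, \(\prod_i\kappa_i>1\). By the same inequality, \(\beta^j\cdot(1/\beta^l)>3\) whenever \(l<j\).

Choose times \(0=\sigma_0<\ldots<\sigma_{J+1}=T\). Let \(p\) be the path that starts at \(0\) and has velocity \(-1/\beta^j\) on \([\sigma_j,\sigma_{j+1}]\). Choose \(c_j\) so that \(\ell_j(p(\sigma))=3\sigma\) on this interval. The function \(\ell_j(p(\sigma))-3\sigma\) is strictly increasing on \([0,\sigma_j]\), so \(c_0=0\) and \(c_j<0\) for \(j\geq1\). By \eqref{adm}, it is strictly decreasing on \([\sigma_{j+1},\sigma_{j+2}]\). If the lengths of the intervals decrease fast enough, it stays negative on \((\sigma_{j+1},T]\). Then \(\ell_j\) is the only maximal function along \(p\) for \(\sigma_j<\sigma<\sigma_{j+1}\), and only \(\ell_j\) and \(\ell_{j+1}\) are maximal at \(p(\sigma_{j+1})\).

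Near \(p(\sigma_{j+1})\), the difference \(\ell_{j+1}-\ell_j\) increases at a definite rate along every trajectory. Indeed, \((\beta^{j+1}-\beta^j)\cdot(1/\beta)\) decreases as \(\beta\) moves along the segment from \(\beta^j\) to \(\beta^{j+1}\), and its final value is positive by \eqref{adm}. So \(p\) is the only trajectory starting at \(0\). Trajectories starting near \(0\) are also unique on \([0,T]\), cross the same walls, and have endpoint depending affinely on the starting point.

Let \(V=\{w\in\R^3:\one\cdot w=0\}\). Suppose that, before the wall \(\{\ell_j=\ell_{j+1}\}\), a trajectory is displaced from \(p\) by \(w/\beta^j\), with \(w\in V\). It reaches the wall with delay \(\kappa\cdot w/(\kappa\cdot\one-3)\). After the wall, its displacement is therefore \((T_\kappa w)/\beta^{j+1}\), where
\[
T_\kappa w=\kappa w-\frac{\kappa\cdot w}{\kappa\cdot\one-3}\,(\kappa-\one)\in V .
\]
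To prove Proposition \ref{flow}, it is enough to find compositions of the maps \(T_\kappa\) with arbitrarily large norm, for which all the \(\beta^j\) stay in the interior of \([1/100,1/2]^3\).

\subsection{Amplification}
By continuity, we may also use ratios \(\kappa\neq\one\) with \(\sum_i1/\kappa_i=3\), and limits of the resulting maps. We need two kinds of steps.

\emph{Rotations.} Let \(e\in V\) be a unit vector, and let \(1/\kappa=\one-\epsilon e\). Then \(\kappa\cdot\one-3=\epsilon^2+O(\epsilon^3)\). As \(\epsilon\to0\), we have \(\kappa\to\one\) and \(T_\kappa w\to w-(e\cdot w)e\). So orthogonal projections onto lines in \(V\) can be approximated with an arbitrarily small change of \(\beta\). Projecting successively onto many nearby lines, we can turn a given vector into any prescribed direction, with arbitrarily small loss of length.

\emph{Stretches.} For \(\epsilon>0\), let
\[
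\kappa=\Big(1+\epsilon,\ 1+\epsilon,\ \frac{1+\epsilon}{1+3\epsilon}\Big).
\]
Then \(\sum_i1/\kappa_i=3\), and \(T_\kappa\) multiplies the vector \((1,-1,0)\) by \(1+\epsilon\).

A loop consists of the three cyclic permutations of this stretch, each preceded by a rotation into the direction being stretched. It multiplies the length of our vector by \((1+\epsilon)^3\), and it multiplies every entry of \(\beta\) by
\[
\frac{(1+\epsilon)^3}{1+3\epsilon}\in[1,1+3\epsilon^2].
\]
Start from \(\beta^0=\one/50\), and perform \(k\) loops with \(\epsilon=k^{-1/2}\). Since \(e^3/50<1/2\), for large \(k\) all the \(\beta^j\) lie in the interior of \([1/100,1/2]^3\). The length of the vector is multiplied by \((1+k^{-1/2})^{3k}\), which tends to infinity. This proves Proposition \ref{flow}. \qed

\begin{thebibliography}{LWZ26}

\bibitem[AM07]{AM} E. Acerbi and G. Mingione, \emph{Gradient estimates for a class of parabolic systems}, Duke Math. J. \textbf{136} (2007).

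\bibitem[BK07]{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem[CaC95]{CaC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem[CP98]{CP} L. Caffarelli and I. Peral, \emph{On \(W^{1,p}\) estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. \textbf{51} (1998).

\bibitem[CCT21]{CCT} J. Cao, L.-J. Cheng and A. Thalmaier, \emph{Hessian heat kernel estimates and Calder\'on--Zygmund inequalities on complete Riemannian manifolds}, preprint, 2021.

\bibitem[CC96]{CC96} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

\bibitem[CC97]{CC97} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

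\bibitem[CN13]{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013).

\bibitem[CT94]{CT} J. Cheeger and G. Tian, \emph{On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay}, Invent. Math. \textbf{118} (1994).

\bibitem[CW17]{CW} X. Chen and Y. Wang, \emph{On the regularity problem of complex Monge--Amp\`ere equations with conical singularities}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem[Chi24]{Chiu} S.-K. Chiu, \emph{Subquadratic harmonic functions on Calabi--Yau manifolds with maximal volume growth}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem[CS22]{CS} S.-K. Chiu and G. Sz\'ekelyhidi, \emph{Higher regularity for singular K\"ahler--Einstein metrics}, arXiv:2202.11083.

\bibitem[Col97]{Col} T. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. \textbf{145} (1997).

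\bibitem[dBE20]{dBE} M. de Borbon and G. Edwards, \emph{Schauder estimates on products of cones}, arXiv:2002.07668.

\bibitem[dBS17]{dBS} M. de Borbon and C. Spotti, \emph{Calabi--Yau metrics with conical singularities along line arrangements}, arXiv:1712.07967.

\bibitem[DN23]{DN} G. De Philippis and J. N\'u\~nez-Zimbr\'on, \emph{The behavior of harmonic functions at singular points of RCD spaces}, Manuscripta Math. \textbf{171} (2023).

\bibitem[Don12]{Don} S. Donaldson, \emph{K\"ahler metrics with cone singularities along a divisor}, Essays in mathematics and its applications, Springer, 2012.

\bibitem[GP16]{GP} H. Guenancia and M. P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. \textbf{103} (2016).

\bibitem[GPi15]{GuP} B. G\"uneysu and S. Pigola, \emph{The Calder\'on--Zygmund inequality and Sobolev spaces on noncompact Riemannian manifolds}, Adv. Math. \textbf{281} (2015).

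\bibitem[GS18]{GS} B. Guo and J. Song, \emph{Schauder estimates for equations with cone metrics, II}, arXiv:1809.03116.

\bibitem[GSS26]{GSS} B. Guo, J. Song and J. Sturm, \emph{Geometric stability for complex Monge--Amp\`ere equations}, arXiv:2609.28978.

\bibitem[HS17]{HS} H.-J. Hein and S. Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES \textbf{126} (2017).

\bibitem[JS26]{JS} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler--Ricci flow I}, arXiv:2609.39620.

\bibitem[Kle25]{Kl} J. J. Klemmensen, \emph{A Liouville theorem and \(C^\alpha\)-estimate for Calabi--Yau cones}, arXiv:2502.02361.

\bibitem[Ko03]{Ko} S. Ko\l odziej, \emph{The Monge--Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. \textbf{52} (2003).

\bibitem[LWZ26]{LWZ} H. Li, B. Wang and K. Zheng, \emph{Global \(C^{2,\alpha}\) estimate for complex Monge--Amp\`ere equations on compact K\"ahler manifolds}, arXiv:2610.14870.

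\bibitem[Li12]{Li} P. Li, \emph{Geometric analysis}, Cambridge University Press, 2012.

\bibitem[OS12]{OS} S. Ohta and K.-T. Sturm, \emph{Non-contraction of heat flow on Minkowski spaces}, Arch. Ration. Mech. Anal. \textbf{204} (2012).

\bibitem[SC02]{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.

\bibitem[Wan06]{Wang} X.-J. Wang, \emph{Schauder estimates for elliptic and parabolic equations}, Chinese Ann. Math. Ser. B \textbf{27} (2006).

\bibitem[Yan70]{Yano} K. Yano, \emph{Integral formulas in Riemannian geometry}, Marcel Dekker, 1970.

\end{thebibliography}

\end{document}
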